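# Robust Multiclass Classification: A Constant Factor Approximation for All Log-Concave Distributions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the problem of learning a $K$-class linear classifier in $\mathbb R^d$ from corrupted data, when the covariates have an unknown log-concave distribution. If opt denotes the error of the best linear classifier, the best known polynomial time algorithm has error $\widetilde O(K\,\mathrm{opt})+\varepsilon$. We give a polynomial time algorithm with error $C\,\mathrm{opt}+\varepsilon$ for a universal constant $C$. This determines the achievable error up to a constant factor, which was open even for Gaussian covariates. If an adversary also replaces a fraction $\eta$ of the observations, covariates included, the error is $C(\mathrm{opt}+\eta)+\varepsilon$. The same bound holds when opt is taken over all partitions into $K$ convex cells, and when each class, rather than the whole population, has a log-concave density. The algorithm has no tuning parameters. It alternates between solving a convex quadratic program and deleting one observation.

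*Keywords* - multiclass classification, agnostic learning, nasty noise, log-concave distributions, outlier removal, Poincaré inequality.

## 1 Introduction

**Overview:** A multiclass linear classifier assigns to $x\in\mathbb R^d$ the label
$$f(x)=\arg\max_{i\le K}\,(w_i^\top x+b_i),\tag{1.1}$$
with ties resolved in favour of the smallest index. Such a rule can be learned from clean data by linear programming. When the labels are arbitrary, one aims to come close to opt, the smallest error of any rule (1.1). Under lattice hardness assumptions, error $\mathrm{opt}+\varepsilon$ cannot be reached in polynomial time, even for two classes and Gaussian covariates (Diakonikolas, Kane and Ren 2023, Tiegel 2023). The natural target is therefore $O(\mathrm{opt})+\varepsilon$. A harder variant is the nasty noise model of Bshouty, Eiron and Kushilevitz (2002). There an adversary inspects the sample and replaces a fraction $\eta$ of it, and the target is $O(\eta)+\varepsilon$.

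Much is known for two classes. For halfspaces through the mean of an isotropic log-concave law, both targets have been met (Awasthi, Balcan and Long 2017, Shen 2021, improving on Klivans, Long and Servedio 2009). For general halfspaces under nasty noise, Diakonikolas, Kane and Stewart (2018) obtain $O(\eta)$ in the Gaussian case and a square root type bound in the log-concave case. Zheng (2026) obtains $O(\mathrm{opt})$ for general halfspaces under log-concave laws when only the labels are corrupted.

For many classes, the known results lose either in time or in accuracy. With Gaussian covariates, Diakonikolas, Iakovidis, Kane and Zarifis (2025) reach $O(\mathrm{opt})+\varepsilon$ in time $\mathrm{poly}(d)\,2^{\mathrm{poly}(K/\varepsilon)}$. Diakonikolas, Iakovidis and Ma (2026) ask what error is possible in time $\mathrm{poly}(d,K,1/\varepsilon)$. They obtain $\widetilde O(K^{3/2}\sqrt{\mathrm{opt}})+\varepsilon$ in general and $O(\mathrm{opt})+\varepsilon$ for $K=3$, again for Gaussian covariates. The work closest to ours is Diakonikolas, Kane and Ma (2026). For every log-concave law, they obtain $\widetilde O(K\,\mathrm{opt})+\varepsilon$ in polynomial time and $O(K)\,\mathrm{opt}+\varepsilon$ in quasi-polynomial time. These results all concern label noise. Adhikari and Zeng (2026) study noise tolerant multiclass learning under a margin condition, which we do not impose.

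A factor $K$ arises naturally when each pair of classes is separated on its own, since one wrong label enters $K-1$ binary problems. In this paper we fit all pairwise separators jointly. Each observation divides a single unit of weight among the pairs that involve its label, so its total influence is bounded. The division is chosen so that the reweighted law of every class remains log-concave.

**Main Contributions: 1.** We give an algorithm with sample size and running time $\mathrm{poly}(d,K,1/\varepsilon)$ whose error is $O(\mathrm{opt})+\varepsilon$ under every log-concave law (Corollary 1). The constant depends on neither $K$ nor $d$. This answers the question of Diakonikolas, Iakovidis and Ma (2026) up to the value of the constant.

**2.** The same algorithm has error $O(\eta)+\varepsilon$ under nasty noise (Theorem 3.1). This order is optimal for any method. For $K=2$ the output is a halfspace. To our knowledge the bound is new even in that case, for general halfspaces under log-concave laws.

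**3.** The benchmark may be any partition into $K$ convex cells. The population need not be log-concave if each class is, and the class probabilities and covariances are arbitrary. The algorithm is not told $\eta$, opt, or any moments.

As in the two polynomial time results above, the output for $K\ge3$ need not have the form (1.1). Our constant and the degree of our polynomial are large, and we have not optimised them. The one deep result that we use is Letwin's (2026) variance bound for quadratic forms of log-concave vectors.

**Outline:** Section 2 describes the model and the proposed classifier. Section 3 states the results and outlines the main proof, and Section 4 concludes. Complete proofs are in the appendix.

## 2 Proposed Classifier

### 2.1 Classification model

Let $K\ge2$ and $[K]=\{1,\dots,K\}$. A probability measure on $\mathbb R^d$ is *log-concave* if it has a log-concave density on the affine hull of its support. Let $P$ be the law of a clean observation $(X,Y)\in\mathbb R^d\times[K]$. For each class of positive probability, let $P_i$ be the law of $X$ given $Y=i$.

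**Assumption 1.** *Each $P_i$ is log-concave. For any two classes of positive probability, some affine function is almost surely nonnegative on one of them and almost surely negative on the other.*

This holds when $X$ is log-concave and $Y=f(X)$ for a rule (1.1), since the cells of $f$ are convex.

The *clean sample* $(X_s,Y_s)_{s\le n}$ is drawn independently from $P$. An adversary who sees it produces the *observed sample* $(x_s,y_s)_{s\le n}$ in $\mathbb R^d\times[K]$. Let $B$ be the set of indices at which the two samples differ, and let $m=|B|$. The learner knows neither $B$ nor $m$, and its random choices are made after the adversary acts.

### 2.2 Balanced relabelling

Fix a set $S\subseteq[n]$ of retained indices, and put $S_i=\{s\in S:y_s=i\}$. We give each $s\in S$ a fractional label $q_s$ in the probability simplex $\Delta\subset\mathbb R^K$ by solving
$$\min\ \frac12\sum_{s\in S}|q_s|^2\tag{2.1}$$
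subject to
$$\sum_{s\in S_i}q_{sj}\,(1,x_s)=\sum_{s\in S_j}q_{si}\,(1,x_s)\qquad\text{for all }i<j.\tag{2.2}$$
The objective spreads the labels as much as possible. The constraint says that the weight passed from class $i$ to class $j$ has the same total and the same mean as the weight passed back. The observed labels form a feasible point.

All constraints are linear, so Lagrange multipliers exist. The multiplier of (2.2) is an affine function $\ell_{ij}$ on $\mathbb R^d$. Set $\ell_{ji}=-\ell_{ij}$ and $\ell_{ii}=0$. We call any such antisymmetric array $\ell$ of affine functions a *score system*. The Lagrangian is
$$\sum_{s\in S}\Big(\tfrac12|q_s|^2-\sum_jq_{sj}\,\ell_{y_sj}(x_s)\Big).$$
Hence the optimal $q_s$ is the Euclidean projection of $(\ell_{y_sj}(x_s))_{j\le K}$ onto $\Delta$. Writing $\Pi$ for this projection,
$$q_{sj}=\omega_{y_sj}(x_s),\qquad\text{where}\qquad\omega_{ij}(x)=\Pi\big(\ell_{i1}(x),\dots,\ell_{iK}(x)\big)_j.\tag{2.3}$$

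A score system defines a classifier $h_\ell$. We set $h_\ell(x)=i$ if $\ell_{ij}(x)<0$ for all $j\ne i$. By antisymmetry there is at most one such $i$. If there is none, we set $h_\ell(x)=1$.

For $i\neq j$ define the exchanged weights, their total, and (when $a_{ij}>0$) their distributions:
$$a_{ij}=\frac1n\sum_{s\in S_i}q_{sj},\qquad W=\sum_{i\ne j}a_{ij},\qquad A_{ij}=\frac1{na_{ij}}\sum_{s\in S_i}q_{sj}\,\delta_{x_s}.$$
Sums over $i\ne j$ run over ordered pairs. By (2.2), $a_{ij}=a_{ji}$, and $A_{ij}$ and $A_{ji}$ have the same mean.

### 2.3 Deletion rule

By a *quadratic* we mean a polynomial on $\mathbb R^d$ of degree at most two. For a probability measure $\nu$ with covariance matrix $\Sigma_\nu$ and a quadratic $u$, let
$$\mathcal E_\nu(u)=E_\nu\big[\nabla u^\top\Sigma_\nu\nabla u\big].$$
If $\mathcal E_\nu(u)=0$, the affine map $\Sigma_\nu^{1/2}\nabla u$ vanishes on the affine hull of the support, and so $u$ is constant there. Thus, when $\nu$ is finitely supported and is not a point mass,
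$$\Lambda(\nu)=\max\big\{\mathrm{Var}_\nu(u)/\mathcal E_\nu(u):\ u\text{ quadratic},\ \mathcal E_\nu(u)>0\big\}$$
is a finite generalised eigenvalue. Affine $u$ show that $\Lambda(\nu)\ge1$.

The algorithm starts with $S=[n]$. Round $t=0,1,\dots$ has four steps.

1. Solve (2.1)–(2.2). Record a score system $\ell^t$ of multipliers and the total $W_t$. Stop if $W_t=0$.
2. Draw an ordered pair $(i,j)$ with probability $a_{ij}/W_t$, and put $A=A_{ij}$.
3. Find a quadratic $u$ with $\mathrm{Var}_A(u)\ge0.99\,\Lambda(A)\,\mathcal E_A(u)>0$.
4. Draw $s\in S_i$ with probability proportional to $q_{sj}\,(u(x_s)-E_Au)^2$, and delete it from $S$.

If $A$ is a point mass, we skip steps 3 and 4 and delete an arbitrary element of $S_i$. The algorithm stops by round $n$. The **proposed classifier** is
$$\hat h=h_{\ell^{\hat t}},\qquad\text{where }\hat t\text{ minimises }W_t+t/n.\tag{2.4}$$

**Remark 1.** On rational data each round takes time polynomial in the bit length of the input. Convex quadratic programs can be solved exactly (Kozlov, Tarasov and Khachiyan 1979). Given the solution, the optimality conditions are linear inequalities in the multipliers. Step 3 is a bisection on $\lambda$, using symmetric Gaussian elimination to find a negative direction of the form $\lambda\mathcal E_A-\mathrm{Var}_A$ when one exists. Only the set $S$ is carried between rounds, so bit lengths do not accumulate. Section 3.4 treats the rounding of real data.

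**Remark 2.** Several ingredients are known. The map $\Pi$ is the sparsemax of Martins and Astudillo (2016), and (2.1) is dual to minimising their loss with pairwise scores. The view of such duals as matching weighted class means goes back to Bennett and Bredensteiner (2000). Pairwise separators were used for the present problem by Diakonikolas, Iakovidis and Ma (2026). Filtering with a quadratic of large variance is due to Diakonikolas et al. (2016), and alternating a fit with a filter appears in Diakonikolas et al. (2019). Kothari, Steinhardt and Steurer (2018) used Poincaré inequalities to certify moment bounds. What we add is the joint pairwise program, and the observation that its weights preserve log-concavity while summing to at most one per observation.

## 3 Analysis of Proposed Classifier

### 3.1 Regular distributions

A random vector is *isotropic* if it has mean zero and identity covariance. We use the following result.

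**Theorem (Letwin 2026, Theorem 1.2).** *If $Z$ is an isotropic log-concave random vector and $M$ is a symmetric matrix, then $\mathrm{Var}(Z^\top MZ)\le 2E|2MZ|^2=8\|M\|_F^2$.*

With a different universal constant, this is also a special case of the Kannan–Lovász–Simonovits inequality (see Bizeul, Klartag and Lehec 2026). We need it in an affine invariant form.

**Lemma 3.1.** *If $\nu$ is log-concave, then $\mathrm{Var}_\nu(u)\le3\,\mathcal E_\nu(u)$ for every quadratic $u$.*

To leave room for sampling error, we call a probability measure $\nu$ *regular* if
$$\mathrm{Var}_\nu(u)\le4\,\mathcal E_\nu(u)\qquad\text{for every quadratic }u.\tag{3.1}$$

### 3.2 Main results

Throughout, $\varepsilon,\delta\in(0,1/4)$ and
$$n\ \ge\ C_0\,K^6\,\big(d+\log(n/\delta)\big)^{10}\,\varepsilon^{-2},\tag{3.2}$$
where $C_0$ is a sufficiently large universal constant. A sample size polynomial in $d$, $K$, $1/\varepsilon$ and $\log(1/\delta)$ meets this condition.

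**Theorem 3.1.** *Under Assumption 1 and (3.2), for every adversary, with probability at least $1-\delta$,*
$$P\big(\hat h(X)\ne Y\big)\ \le\ C\,\frac mn+\varepsilon,\qquad C=81000.$$

The number $m$ may depend on the clean sample. Linear dependence on $m/n$ is unavoidable. To see this, let $X$ be uniform on $[0,1]$, with two classes split at either $1/2$ or $1/2+\eta/2$. For large $n$, an adversary with budget $\eta n$ can make the two samples identical with high probability. Any classifier has error at least $\eta/4$ under one of the two laws.

**Proof Outline of Theorem 3.1.** We compare the weights on the observed sample with the weights that the same scores put on the clean sample. For a score system $\ell$ and $i\ne j$, let
$$\hat p_{ij}=\frac1n\sum_{s:Y_s=i}\omega_{ij}(X_s),\qquad\hat\nu_{ij}=\frac1{n\hat p_{ij}}\sum_{s:Y_s=i}\omega_{ij}(X_s)\,\delta_{X_s},$$
the latter when $\hat p_{ij}>0$. Lemma 3.2 gives the properties of the weights that we need.

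**Lemma 3.2.** *For every score system, each $\omega_{ij}$ is the positive part of a concave function. Further,*
$$\tfrac12\,\mathbb I\big(h_\ell(x)\ne i\big)\ \le\ \sum_{j\ne i}\omega_{ij}(x)\ \le\ 1.\tag{3.3}$$

Thus the population version of $\hat\nu_{ij}$ is log-concave. Lemma 3.3 transfers Lemma 3.1 to the sample, uniformly over score systems. Put $\alpha=\varepsilon/(20K^2)$.

**Lemma 3.3.** *Under Assumption 1 and (3.2), with probability at least $1-\delta/2$, the clean sample has the following properties.*

*(a) For every score system, $P(h_\ell(X)\ne Y)\le2\sum_{i\ne j}\hat p_{ij}+\varepsilon/10$.*

*(b) For every score system, $\hat\nu_{ij}$ is regular whenever $\hat p_{ij}\ge3\alpha/4$.*

*(c) For any two classes that occur in it, some affine function is nonnegative at all points of one and negative at all points of the other.*

The measures $A_{ij}$ and $A_{ji}$ have the same mean, while their clean versions lie on opposite sides of a hyperplane. So in one of the two classes, corruption has moved the mean out of a halfspace that contains all the clean points. Lemma 3.4 shows that a small amount of corruption can do this only by dominating the deletion probabilities in step 4. Put $\theta=1/626$.

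**Lemma 3.4.** *Let $\nu,A,G$ be finitely supported probability measures with $\nu\ge(1-\theta)G$ and $A\ge(1-\theta)G$. Suppose that $\nu$ is regular, and that some affine function $v$ is positive on the support of $\nu$ and has $E_Av=0$. Then $A$ is not a point mass, and every $u$ allowed in step 3 satisfies*
$$E_G(u-E_Au)^2\le\tfrac1{16}\,\mathrm{Var}_A(u).$$

By the upper bound in (3.3), the corrupted and deleted weight in round $t$, summed over all pairs, is at most $(2m+t)/n$. This is the step that avoids the factor $K$. While $W_t$ is much larger than this quantity and than $K^2\alpha$, the pair drawn in step 2 is likely to be only slightly corrupted. Lemma 3.4 then shows that a corrupted observation is deleted with probability at least $1/3$. There are only $m$ corrupted observations, so $W_t$ must become small within $O(m+\log(1/\delta))$ rounds. Appendix A gives the details.

### 3.3 Performance under model misspecification

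Now let $D$ be a law on $\mathbb R^d\times[K]$ that need not satisfy Assumption 1. Let $\mathcal C_K$ be the set of classifiers $f$ whose cells $f^{-1}(i)$ are convex Borel sets, and put
$$\mathrm{opt}_{\mathcal C}=\inf_{f\in\mathcal C_K}D\big(f(X)\ne Y\big).$$
Every rule (1.1) lies in $\mathcal C_K$, so $\mathrm{opt}_{\mathcal C}\le\mathrm{opt}$.

**Corollary 1.** *Suppose that, under $D$, either*

*(i) $X$ is log-concave, the labels being arbitrary, or*

*(ii) each class of positive probability has a log-concave density on $\mathbb R^d$.*

*Draw $n$ observations from $D$, with $n$ as in (3.2), and let an adversary replace at most $\eta n$ of them. Then, with probability at least $1-2\delta$,*
$$D\big(\hat h(X)\ne Y\big)\le10^5\,(\mathrm{opt}_{\mathcal C}+\eta)+2\varepsilon.$$

Case (i) with $\eta=0$ is the agnostic learning problem of the introduction.

### 3.4 Performance with rounded data

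The next result shows that polynomially many bits of each covariate suffice.

**Proposition 3.1.** *Suppose in addition that the law of $X$ is log-concave with covariance matrix at least $\sigma^2I$, $\sigma>0$, or is a mixture of such laws. Let every coordinate of the sample be rounded down to a multiple of $\rho$ before the adversary acts. There is a universal constant $C_1$ such that, if*
$$0<\rho\le\sigma\delta\,2^{-C_1(d+K)}/n,$$
*then Theorem 3.1 and Corollary 1 remain valid with their failure probabilities increased by $\delta$.*

## 4 Conclusion

We showed that multiclass linear classifiers, and convex partitions in general, can be learned under log-concave laws in polynomial time with error a constant multiple of the noise rate. The constant does not depend on the number of classes, and the noise may affect the covariates as well as the labels. We do not know whether the same guarantee is possible with an output of the form (1.1) for all $K$. Nor do we treat the partial and testable learning models of Diakonikolas, Kane and Ma (2026).

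# Proofs of main results

**Outline:** Appendix A derives Theorem 3.1 and Corollary 1 from the four lemmas, which are proved in Appendix B. Appendix C proves Proposition 3.1.

## A Proofs of Theorem 3.1 and Corollary 1

### A.1 Proof of Theorem 3.1

Fix a clean sample with the properties in Lemma 3.3, and fix the observed sample. The only remaining randomness is that of the algorithm.

**Step 1: Account for corrupted and deleted weight.** Consider round $t$, so that $|S|=n-t$. Define all weights from the score system $\ell^t$. The weight common to the clean and observed samples is
$$c_{ij}=\frac1n\sum_{s\in S_i\setminus B}\omega_{ij}(x_s)\ \le\ \min(a_{ij},\hat p_{ij}).$$
At most $m$ indices lie in $S\cap B$, and at most $m+t$ lie outside $S\setminus B$. The upper bound in (3.3) therefore gives
$$\sum_{i\ne j}(a_{ij}-c_{ij})\le\frac mn,\qquad\sum_{i\ne j}(\hat p_{ij}-c_{ij})\le\frac{m+t}n.\tag{A.1}$$
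By the second inequality and Lemma 3.3(a), in every round
$$P\big(h_{\ell^t}(X)\ne Y\big)\le2\Big(W_t+\frac tn\Big)+\frac{2m}n+\frac\varepsilon{10}.\tag{A.2}$$

Let $e_{ij}=(a_{ij}-c_{ij})+(\hat p_{ij}-c_{ij})$. Call $(i,j)$ *sound* if
$$a_{ij}\ge\alpha\qquad\text{and}\qquad e_{ij}+e_{ji}\le\theta a_{ij}.$$
This property is symmetric in $i$ and $j$. A pair that is not sound has $a_{ij}\le\alpha+(e_{ij}+e_{ji})/\theta$. By (A.1), the sum of $a_{ij}$ over all such pairs is at most
$$U_t=K^2\alpha+1252\,\frac{2m+t}n.\tag{A.3}$$

**Step 2: A sound pair exposes a corrupted observation.** Let $(i,j)$ be sound. Then $\hat p_{ij}\ge c_{ij}\ge(1-\theta)a_{ij}\ge3\alpha/4$, so $\hat\nu_{ij}$ is regular. Define the probability measure
$$G_{ij}=\frac1{nc_{ij}}\sum_{s\in S_i\setminus B}\omega_{ij}(x_s)\,\delta_{x_s}.$$
We have $A_{ij}\ge(c_{ij}/a_{ij})G_{ij}\ge(1-\theta)G_{ij}$. Also,
$$\hat p_{ij}-c_{ij}\le\theta a_{ij}-(a_{ij}-c_{ij})\le\theta c_{ij},$$
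so $\hat\nu_{ij}\ge(c_{ij}/\hat p_{ij})G_{ij}\ge(1-\theta)G_{ij}$. The same statements hold for $(j,i)$.

By Lemma 3.3(c), after exchanging $i$ and $j$ if necessary, there is an affine $g$ with $g\ge0$ on the support of $\hat\nu_{ij}$ and $g<0$ on the support of $\hat\nu_{ji}$. By (2.2), $g$ has the same mean $\bar g$ under $A_{ij}$ and $A_{ji}$.

- If $\bar g<0$, Lemma 3.4 applies to $(\hat\nu_{ij},A_{ij},G_{ij})$ with $v=g-\bar g$.
- If $\bar g\ge0$, it applies to $(\hat\nu_{ji},A_{ji},G_{ji})$ with $v=\bar g-g$.

Suppose that the algorithm draws an ordered pair $(i,j)$ to which the lemma applies. The probability that step 4 deletes an index outside $B$ is then
$$\frac{c_{ij}}{a_{ij}}\cdot\frac{E_{G_{ij}}(u-E_{A_{ij}}u)^2}{\mathrm{Var}_{A_{ij}}(u)}\le\frac1{16}.$$

**Step 3: Bound the number of rounds.** Let $T$ be the first round with $W_t\le4U_t$. It exists because $W_t=0$ in the last round.

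In a round $t<T$, sound pairs carry more than $3/4$ of $W_t$ by (A.3). Since $a_{ij}=a_{ji}$, the ordered pairs to which Lemma 3.4 applies carry at least $3/8$ of $W_t$. So, given the past, the deleted index lies in $B$ with probability at least $\frac38\cdot\frac{15}{16}>\frac13$.

Let $L=\lceil6m+24\log(2/\delta)\rceil$. For $t<T$, let $I_t$ indicate that round $t$ deletes an index in $B$. For $t\ge T$, put $I_t=1$. Then $\sum_{t<L}I_t$ stochastically dominates a binomial variable with parameters $L$ and $1/3$. If $T>L$, this sum is at most $m\le L/6$. By the Chernoff bound,
$$\Pr(T>L)\le e^{-L/24}\le\delta/2.$$

**Step 4: Conclude.** On the event $T\le L$, (2.4) and (A.3) give
$$W_{\hat t}+\frac{\hat t}n\le4U_T+\frac Tn\le\frac\varepsilon5+\frac{10016\,m+5009\,L}n.$$
Substituting in (A.2),
$$P\big(\hat h(X)\ne Y\big)\le80142\,\frac mn+\frac\varepsilon2+\frac{10018\,(24\log(2/\delta)+1)}n.$$
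The last term is at most $\varepsilon/2$ by (3.2). The total failure probability is at most $\delta$. ∎

### A.2 Proof of Corollary 1

Choose $f\in\mathcal C_K$ with error $o\le\min(\mathrm{opt}_{\mathcal C}+1/n,\,1-1/K)$. This is possible because the best constant classifier has error at most $1-1/K$. In case (i), let $P$ be the law of $(X,f(X))$. In case (ii), let $P$ be $D$ conditioned on $f(X)=Y$. In both cases the total variation distance between $P$ and $D$ is at most $o$.

Each $P_i$ is a log-concave law conditioned on a convex set, and so is log-concave. Let $H$ be the affine hull of the support of $X$. Two cells of positive probability meet $H$ in disjoint convex sets. These are separated by a hyperplane of $H$, which has probability zero because $X$ has a density on $H$. Thus $P$ satisfies Assumption 1.

Couple each draw from $D$ with a draw from $P$, independently across draws, so that they differ with probability at most $o$. The number $N$ of differences satisfies $Ee^{N/10}\le\exp(no(e^{1/10}-1))$. By Markov's inequality, $N\le1.1\,no+10\log(1/\delta)$ with probability at least $1-\delta$.

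The observed sample differs from the $P$-sample at $m\le N+\eta n$ indices. By Theorem 3.1, with probability at least $1-2\delta$,
$$D\big(\hat h(X)\ne Y\big)\le o+81000\Big(\eta+1.1\,o+\frac{10\log(1/\delta)}n\Big)+\varepsilon.$$
By (3.2), this is at most $10^5(\mathrm{opt}_{\mathcal C}+\eta)+2\varepsilon$. ∎

## B Proofs of intermediate lemmas

We write $\mathrm{sd}$ for the standard deviation. The following comparison is used twice:
$$E_\nu v^2\le c\,E_{\nu'}v^2\ \text{ for all affine }v\quad\Longrightarrow\quad\mathcal E_\nu(u)\le c^2\,\mathcal E_{\nu'}(u)\ \text{ for all quadratics }u.\tag{B.1}$$
Indeed, $\mathrm{Var}_\nu(v)\le E_\nu(v-E_{\nu'}v)^2\le c\,\mathrm{Var}_{\nu'}(v)$, so $\Sigma_\nu\preceq c\,\Sigma_{\nu'}$. It remains to apply the hypothesis to each coordinate of the affine map $\Sigma_{\nu'}^{1/2}\nabla u$.

**Proof of Lemma 3.1:** The case of a point mass is trivial. Otherwise, write a vector with law $\nu$ as $\mu+\Gamma Z$, where $Z$ is isotropic and log-concave in the dimension of the support, and $\Gamma\Gamma^\top=\Sigma_\nu$. Let $u(\mu+\Gamma z)=z^\top Mz+w^\top z+c$ with $M$ symmetric. By the chain rule,
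$$\mathcal E_\nu(u)=E|2MZ+w|^2=4\|M\|_F^2+|w|^2.$$
Letwin's theorem gives $\mathrm{sd}_\nu(u)\le\sqrt2\cdot2\|M\|_F+|w|$. By the Cauchy–Schwarz inequality, this is at most $\sqrt{3\,\mathcal E_\nu(u)}$. ∎

**Proof of Lemma 3.2:** The optimality conditions for the projection give $\Pi(z)_j=(z_j-\tau)_+$, where $\tau=\tau(z)$ solves $\sum_j(z_j-\tau)_+=1$. For every nonempty $J\subseteq[K]$ we have $\sum_{k\in J}(z_k-\tau)\le1$, with equality when $J$ is the support of $\Pi(z)$. Hence $\tau(z)=\max_J(\sum_{k\in J}z_k-1)/|J|$, and
$$\omega_{ij}(x)=\Big(\min_{\emptyset\ne J\subseteq[K]}\Big\{\ell_{ij}(x)-\frac{\sum_{k\in J}\ell_{ik}(x)-1}{|J|}\Big\}\Big)_+.\tag{B.2}$$
A minimum of affine functions is concave, which proves the first claim.

The upper bound in (3.3) holds because $\Pi$ takes values in $\Delta$. If $h_\ell(x)\ne i$, then $\ell_{ij}(x)\ge0=\ell_{ii}(x)$ for some $j\ne i$. Hence $\omega_{ij}(x)\ge\omega_{ii}(x)$, so $\omega_{ii}(x)\le1/2$. This is the lower bound. ∎

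**Proof of Lemma 3.3:** Part (c) holds almost surely by Assumption 1. We prove (a) and (b) in four steps. Put
$$b=2d\log2+2\log(4n/\delta),\qquad\bar d=d+1+b,\qquad R=2800\,\bar d^{\,4},\qquad\gamma=\frac\alpha{100R}.$$

**Step 1: Discard regions of very low density.** Let $f_i$ be the density of $P_i$ on the affine hull $H_i$ of its support. All integrals below are over $H_i$. A log-concave density is bounded, and
$$\mathcal X_i=\{x\in H_i:f_i(x)\ge e^{-b}\sup f_i\}$$
is convex. For every $z\in H_i$, log-concavity gives
$$\int\sqrt{f_i(x)f_i(z)}\,dx\le\int f_i\Big(\frac{x+z}2\Big)dx\le2^d.$$
Taking the supremum over $z$,
$$P_i(H_i\setminus\mathcal X_i)\le e^{-b/2}\int\sqrt{f_i(x)\sup f_i}\,dx\le\frac\delta{4n}.$$

Let $P'$ be $P$ conditioned on $X\in\mathcal X_Y$. With probability at least $1-\delta/4$, all clean observations satisfy $X_s\in\mathcal X_{Y_s}$. We condition on this event, under which they are independent draws from $P'$. Define
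$$p_{ij}=E_{P'}\big[\mathbb I(Y=i)\,\omega_{ij}(X)\big].$$
When $p_{ij}>0$, let $\nu_{ij}$ be the probability measure on $H_i$ with density $\varphi$ proportional to $\omega_{ij}f_i\,\mathbb I_{\mathcal X_i}$. It is log-concave by Lemma 3.2.

**Step 2: Bound quadratics pointwise.** We claim that, for every quadratic $u$,
$$u(z)^2\le R\,E_{\nu_{ij}}u^2\qquad\text{whenever }z\in\mathcal X_i\text{ and }\omega_{ij}(z)>0.\tag{B.3}$$
Fix such a $z$, and put $x_\lambda=(1-\lambda)x+\lambda z$ for $0\le\lambda\le1/(2\bar d)$. Suppose that $\varphi(x)>0$. Then $x_\lambda\in\mathcal X_i$, and
$$\omega_{ij}(x_\lambda)\ge(1-\lambda)\,\omega_{ij}(x),\qquad f_i(x_\lambda)\ge f_i(x)^{1-\lambda}f_i(z)^\lambda\ge e^{-\lambda b}f_i(x).$$
So $\varphi(x)\le(1-\lambda)^{-1}e^{\lambda b}\varphi(x_\lambda)$ for all $x$. Changing variables and using $(1-\lambda)^{-1}\le e^{2\lambda}$,
$$\int u(x_\lambda)^2\varphi(x)\,dx\le(1-\lambda)^{-d-1}e^{\lambda b}\,E_{\nu_{ij}}u^2\le e\,E_{\nu_{ij}}u^2.$$

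The function $\lambda\mapsto u((1-\lambda)x+\lambda z)$ is a polynomial of degree at most two, with value $u(z)$ at $\lambda=1$. Lagrange interpolation at $0,\kappa,2\kappa$, where $\kappa=1/(4\bar d)$, gives
$$u(z)=\frac{(1-\kappa)(1-2\kappa)}{2\kappa^2}\,u(x)-\frac{1-2\kappa}{\kappa^2}\,u(x_\kappa)+\frac{1-\kappa}{2\kappa^2}\,u(x_{2\kappa}).$$
The absolute values of the coefficients sum to at most $2/\kappa^2=32\bar d^{\,2}$. Taking $L^2(\nu_{ij})$ norms in $x$ proves (B.3), since $32^2e<2800$.

**Step 3: Uniform convergence over sets.** For fixed $i\ne j$, consider the sets
$$F=\{(x,y):y=i,\ \omega_{ij}(x)\,u(x)^2>r\},\tag{B.4}$$
as the score system, the quadratic $u$ and the level $r\ge0$ vary. By (B.2), the inequality in (B.4) is a conjunction of fewer than $2^K$ polynomial inequalities. These have degree at most $8$ jointly in $x$ and in $O(Kd+d^2)$ real parameters. We use two standard results.

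- A family of sets with $k$ real parameters, defined by a fixed Boolean formula in $N$ polynomial inequalities of degree at most $8$, has VC dimension at most $2k\log_2(64eN)$ (Goldberg and Jerrum 1995, Theorem 2.2).
- Over a family of VC dimension $V$, empirical and true probabilities differ uniformly by $O\big(\sqrt{(V+\log(1/\delta'))/n}\big)$, with probability at least $1-\delta'$ (see Devroye and Lugosi 2001, Chapters 3 and 4).

Here $V=O(K^2d^2)$, and we take $\delta'=\delta/(4K^2)$. Since $\bar d=O(d+\log(n/\delta))$, we have
$$\gamma^{-2}\big(V+\log(1/\delta')\big)=O\big(K^6(d+\log(n/\delta))^{10}\varepsilon^{-2}\big).$$
So by (3.2), with probability at least $1-\delta/4$, the deviation is at most $\gamma/2$ for all pairs $i\ne j$. In particular, the empirical law $\hat P$ of the clean sample satisfies
$$|\hat P(F)-P'(F)|\le\gamma\qquad\text{for every set (B.4)}.\tag{B.5}$$

**Step 4: Deduce (a) and (b).** This step uses only (B.5) and the fact that $X_s\in\mathcal X_{Y_s}$ for all $s$.

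Take $u=1$ and integrate (B.5) over $r\in[0,1]$. This gives $|\hat p_{ij}-p_{ij}|\le\alpha/100$. By (3.3),
$$P\big(h_\ell(X)\ne Y\big)\le\frac\delta{4n}+2\sum_{i\ne j}p_{ij}\le\frac\delta{4n}+\frac{K^2\alpha}{50}+2\sum_{i\ne j}\hat p_{ij},$$
which proves (a).

Now suppose that $\hat p_{ij}\ge3\alpha/4$, so that $p_{ij}\ge\alpha/2$. We drop the subscripts. If $E_\nu u^2=1$, then by (B.3) the function $\mathbb I(y=i)\,\omega(x)u(x)^2$ lies in $[0,R]$ almost surely under both $P'$ and $\hat P$. Integrating (B.5) over $r\in[0,R]$ gives
$$|\hat p\,E_{\hat\nu}u^2-p|\le\alpha/100\le p/50.$$
Also $|\hat p-p|\le p/50$. By scaling, every quadratic satisfies
$$0.95\,E_\nu u^2\le E_{\hat\nu}u^2\le1.05\,E_\nu u^2,$$
where the case $E_\nu u^2=0$ follows directly from (B.3). Lemma 3.1 and (B.1) now yield
$$\mathrm{Var}_{\hat\nu}(u)\le E_{\hat\nu}(u-E_\nu u)^2\le3.15\,\mathcal E_\nu(u)\le\frac{3.15}{0.95^2}\,\mathcal E_{\hat\nu}(u)\le4\,\mathcal E_{\hat\nu}(u).$$
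This proves (b). ∎

**Proof of Lemma 3.4:** Let $Q$ be either $\nu$ or $A$, and write $Q=(1-\theta)G+\theta G'$ with $G'$ a probability measure. For any function $\phi$,
$$\mathrm{Var}_Q(\phi)\ge(1-\theta)\mathrm{Var}_G(\phi)+\theta(1-\theta)(E_G\phi-E_{G'}\phi)^2.$$
Also $E_G\phi-E_Q\phi=\theta(E_G\phi-E_{G'}\phi)$. Since $\theta/(1-\theta)=1/625$,
$$\mathrm{Var}_G(\phi)\le\frac{626}{625}\mathrm{Var}_Q(\phi),\qquad|E_G\phi-E_Q\phi|\le\frac{\mathrm{sd}_Q(\phi)}{25}.\tag{B.6}$$

**Step 1: Quadratics have small variance under $G$.** For an affine function $g$, we have $\mathcal E_\nu(g^2)=4\,E_\nu g^2\,\mathrm{Var}_\nu(g)$. Regularity therefore gives
$$\mathrm{sd}_\nu(g^2)\le4\,E_\nu g^2.\tag{B.7}$$
By (B.6), $E_Gg^2\ge\frac{21}{25}E_\nu g^2$. Since $A\ge(1-\theta)G$, it follows that
$$E_\nu g^2\le\tfrac{626}{525}\,E_Ag^2\le1.2\,E_Ag^2\qquad\text{for every affine }g.\tag{B.8}$$
Combining (B.6), (3.1) and (B.1), every quadratic $u$ satisfies
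$$\mathrm{Var}_G(u)\le\tfrac{626}{625}\cdot4\cdot1.44\;\mathcal E_A(u)\le6\,\mathcal E_A(u).\tag{B.9}$$

**Step 2: Under $\nu$, the mean of $v$ controls its second moment.** We show that
$$E_\nu v^2\le19\,(E_\nu v)^2.\tag{B.10}$$
This is clear if $\mathrm{sd}_\nu(v)=0$. Otherwise put $r=\mathrm{sd}_\nu(v)/E_\nu v$ and $z=(v-E_\nu v)/\mathrm{sd}_\nu(v)$. Since $v>0$ on the support of $\nu$, we have $z+1/r>0$ there. Hence
$$0\le E_\nu\big[(z+1/r)(z-r)^2\big]=E_\nu z^3-r+1/r.$$
By (B.7), $E_\nu z^3=\mathrm{Cov}_\nu(z,z^2)\le4$. Thus $r\le2+\sqrt5$ and $1+r^2\le19$, which is (B.10).

**Step 3: Some quadratic has large variance under $A$.** The function $v$ is positive on the support of $G$ and has mean zero under $A$. So $E_Av^2>0$, and $A$ is not a point mass. Scale $v$ so that $E_Av^2=1$. Applying (B.6) to both $A$ and $\nu$, and then (B.8),
$$0<E_\nu v\le\frac{\mathrm{sd}_A(v)+\mathrm{sd}_\nu(v)}{25}\le\frac{1+\sqrt{1.2}}{25}\le0.084.$$
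By (B.10),
$$E_Gv^2\le\tfrac{626}{625}\,E_\nu v^2\le\tfrac{626}{625}\cdot19\cdot0.084^2<\tfrac15.$$
Thus $E_Av^2-E_Gv^2>4/5$, and (B.6) gives $\mathrm{sd}_A(v^2)\ge20$. Since $\mathcal E_A(v^2)=4$, we conclude that $\Lambda(A)\ge100$.

**Step 4: Conclude.** Any $u$ allowed in step 3 of the algorithm has $\mathcal E_A(u)\le\mathrm{Var}_A(u)/99$. By (B.9) and (B.6),
$$E_G(u-E_Au)^2=\mathrm{Var}_G(u)+(E_Gu-E_Au)^2\le\Big(\frac6{99}+\frac1{625}\Big)\mathrm{Var}_A(u)\le\frac{\mathrm{Var}_A(u)}{16}.\qquad∎$$

## C Proof of Proposition 3.1

For a density $f$ on $\mathbb R^d$ and a vector $w\ne0$, put
$$I(f,w)=|w|\int_{w^\perp}\sup_\lambda f(y+\lambda w)\,dy.$$
This quantity is unchanged when an invertible affine map is applied to the law and its linear part is applied to $w$.

An isotropic log-concave density is at least $2^{-O(d)}\sup f$ on the ball of radius $1/9$ about the origin (Lovász and Vempala 2007, Theorem 5.14). Hence $f((x+z)/2)\ge2^{-O(d)}f(x)$ for all $x$ and all $|z|\le1/9$. Taking $z$ parallel to $w$, the marginal density on $w^\perp$ at $y/2$ is at least $2^{-O(d)}\sup_\lambda f(y+\lambda w)$. Integrating over $y$ gives $I(f,w)\le2^{O(d)}|w|$.

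By invariance, $I(f,w)\le2^{O(d)}/\sigma$ for unit $w$ and log-concave $f$ with covariance at least $\sigma^2I$. The bound extends to mixtures of such densities. In Theorem 3.1 and in both cases of Corollary 1, the density of $X$ under $P'$ is at most $2K$ times such a mixture.

Let $\tilde X$ be the rounded vector. Let $E\subseteq\mathbb R^d$ be a Borel set whose indicator has at most $N$ discontinuities on each line parallel to a coordinate axis. Round the coordinates one at a time. Given the other coordinates of $X$, the $k$th rounding moves the point along a fixed line. It changes the indicator only if the $k$th coordinate is within $\rho$ of one of $N$ points. Summing over $k$,
$$P'\big(\mathbb I_E(X)\ne\mathbb I_E(\tilde X)\big)\le NK\,2^{O(d)}\rho/\sigma.\tag{C.1}$$

Apply (C.1) first to the convex sets $\mathcal X_i$ and to the separating halfspaces of Assumption 1, for which $N\le2$. If $C_1$ is large, then with probability at least $1-\delta$, rounding changes no clean observation's membership in any of these sets. The rounded sample then satisfies Lemma 3.3(c), and $\tilde X_s\in\mathcal X_{Y_s}$ for all $s$.

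Next, on a line, the set $\{\omega_{ij}u^2>r\}$ is defined by fewer than $2^K$ polynomial inequalities of degree at most five, so $N\le5\cdot2^K$. By (C.1), rounding changes the probability of each set (B.4) by at most $1/n\le\gamma/2$. Step 3 of the proof of Lemma 3.3, applied to the rounded law, bounds the sampling deviation by $\gamma/2$. Hence the rounded sample satisfies (B.5).

Step 4 of that proof now gives Lemma 3.3(a) and (b) for the rounded sample. Appendix A.1 uses the clean sample only through Lemma 3.3, and rounding does not increase the number of differences in the coupling of Appendix A.2. The proposition follows. ∎
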